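\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\def\dem{\noindent{\sl Proof.} }
\def\qed{\hfill$\square$\par\medskip}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\N{\mathbb N}\def\R{\mathbb R}\def\PP{\mathbb P}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cT{\mathcal T}
\def\cV{\mathcal V}\def\cL{\mathcal L}\def\cP{\mathcal P}
\def\cO{\mathcal O}\def\gp{\mathfrak p}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Alb}{Alb}\DeclareMathOperator{\Tr}{Tr}
\title{On isogeny classes and Presburger arithmetic\\ in complex function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
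\maketitle
\footnotetext{MSC: 12L12, 14K02, 03C60, 20E42}
\setcounter{section}{-1}

\begin{abstract}
Let $F$ be the function field of a complex curve, for instance $\C(t)$. We show that the group of homomorphisms between two abelian varieties moving in algebraic families is first-order definable in $F$ modulo any fixed integer. This answers a question of Scanlon about the rank of that group. We deduce that $F$ interprets Presburger arithmetic, the Bruhat--Tits buildings of $\mathrm{PGL}_d(\Q_p)$ for $d\geq 3$, and, uniformly in $n$, the rings $\Z/p^n\Z$.
\end{abstract}

\section{Introduction}

Let $Y$ be a smooth connected projective complex curve, and regard $F=\C(Y)$ as a structure in the language of rings. In two variables one knows that arithmetic is present: Kim and Roush \cite{KR} proved that Hilbert's tenth problem is unsolvable over $\C(t_1,t_2)$.

In one variable much less is known. The decidability of the theory of $\C(t)$ is an old open problem (see \cite{Ro}, \cite{Sc}), and until this year it was even conceivable that this theory is stable \cite{JTWY}. That possibility has just been excluded by Dembner and Franklin \cite{DF} and, independently, by Conant, Freitag, Terry and Ye \cite{CFTY}: the field $\C(t)$ has the strict order property.

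A basic source of definable sets is a construction in the spirit of Denef \cite{De}, which Scanlon learned from Pheidas and records in \cite{Sc}. If $E$ and $E'$ are elliptic curves over $\C$, then
$$\Hom(E,E')\simeq E'(\C(E))/E'(\C).$$
Since $\C(E)$ is a quadratic extension of $\C(t)$, this group is interpretable, uniformly in $E$ and $E'$. Its rank is read off its quotient by $2$, so isogeny and complex multiplication are definable relations on $j$-invariants. Two limitations should be noted:
\begin{itemize}
\item The source must be a curve, because nobody knows how to interpret a function field of higher dimension in $\C(t)$. Scanlon asks whether the rank loci are nevertheless definable for families of abelian varieties of any dimension (\cite{Sc}, Question 5.6). He suggests resolving such varieties by Jacobians, and points out that the existence of these resolutions is open.
\item Homomorphisms appear as points, and there is no evident way to compose them. A rank, moreover, is an isogeny invariant and says nothing about the interior of an isogeny class.
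\end{itemize}

In this paper we answer Scanlon's question affirmatively, for every $F$ and without any resolution (corollary \ref{rank}). The answer comes in an integral form, which is precise enough to interpret $(\N,+,<)$ in $F$ (theorem \ref{pres}). We proceed in two steps.

\noindent $1)$ We replace the function field of an abelian variety $A$ by a universal quantifier over a family of curves. A homomorphism $T\to A$ has a section as soon as it has one over each of these curves (theorem \ref{split}). For a suitable $T$, this defines the image of $\Hom(A,B)$ in $\Hom(A[N],B[N])$ (corollary \ref{modN}). The principle that sections of abelian fibrations can be tested on very general curves is due to Graber and Starr \cite{GS}. We prove directly the isotrivial case that we need.

\noindent $2)$ We apply this to the isogeny class of a very general abelian variety with multiplication by an imaginary quadratic field. Seen from one split prime, this class is the set of vertices of a Bruhat--Tits building. A homomorphism taken modulo that prime tells us whether two vertices lie on a common singular line, however far apart they are (theorem \ref{build}). In a building of type $\widetilde A_2$ such lines run in three directions, and this is enough to compare and to add lengths.

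We do not settle the decidability of $\C(t)$. The last section says where the method stops.

\section{Some classical facts}

We gather here the standard tools from logic and topology used later. Varieties and abelian varieties are complex.

\subsection{Definable sets}\label{defsets}

``Definable'' and ``interpretable'' refer to the field $F$, with parameters allowed. We use two facts (for $\C(t)$, see \cite{Sc}, \S 3).
\begin{itemize}
\item[--] The subfield $\C$ is definable. Take $n$ odd with $(n-1)/2$ larger than the genus of $Y$. By the Riemann--Hurwitz formula, $a\in F$ is constant if and only if $a^n+1$ is a square in $F$.
\item[--] The field extensions of $F$ of degree at most $e$ are uniformly interpretable, by means of structure constants. So one may quantify over such extensions and over their elements.
\end{itemize}
If $S$ is a quasi-projective variety, we represent points of $S(\C)$ by homogeneous coordinates, so that it makes sense to speak of definable subsets of $S(\C)$. Constructible sets are definable, and so are images and inverse images of definable sets under morphisms.

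\subsection{Nodal pencils}\label{pencils}

Let $\Sigma$ be a smooth connected projective surface. A pencil $(Z_u)_{u\in\PP^1}$ of ample curves on $\Sigma$ will be called {\it nodal} if any two members meet transversally and every member is reduced with at worst ordinary double points. Let $U\subset\PP^1$ be the set of smooth members, which are connected, and fix $u\in U$. Each node gives a vanishing cycle $\delta_{ij}\in H_1(Z_u,\Z)$, where $i$ indexes the singular members and $j$ the nodes of the $i$-th one. Lefschetz theory (\cite{La}; \cite{Vo}, chapters 2 and 3) gives:
\begin{itemize}
\item[(P1)] The map $H_1(Z_u,\Z)\to H_1(\Sigma,\Z)$ is onto, and its kernel is generated by the $\delta_{ij}$.
\item[(P2)] With a suitable sign convention, the monodromy $\gamma_i$ around the $i$-th singular member satisfies
$$\gamma_i^m(w)=w+m\sum_j\langle w,\delta_{ij}\rangle\,\delta_{ij}\qquad(m\in\Z).$$
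\end{itemize}
Several nodes in one member cause no difficulty in (P1). Blow up the base points, which does not change $H_1$. The complement of a smooth fibre is obtained, up to homotopy, by attaching discs to $Z_u$ along the vanishing cycles. A meridian of the removed fibre already bounds in an exceptional curve.

We shall meet two examples.
\begin{itemize}
\item[(a)] A general pencil of hyperplane sections of $\Sigma$ is nodal.
\item[(b)] Let $C$ be a smooth connected projective curve. Let $h\colon Y\to\PP^1$ and $x\colon C\to\PP^1$ be non-constant, with ramification indices at most $2$, and unramified over $0$ and $\infty$. General linear projections have these properties. Then the curves $Z_u=\{x=uh\}$ form a nodal pencil on $Y\times C$. Indeed $Z_0$ and $Z_\infty$ are reduced unions of horizontal and vertical curves, and they meet transversally. For $u\neq0,\infty$, the curve $Z_u$ is singular only where $x$ and $h$ both ramify, with local equation $z_1^2=z_2^2$.
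\end{itemize}

\section{Testing sections on curves}

\subsection{Extending morphisms}

\begin{prop}\label{ext}
Let $(Z_u)$ be a nodal pencil on $\Sigma$ and let $T$ be an abelian variety.
\begin{itemize}
\item[{\rm $(i)$}] For $u\in U$, two morphisms from $\Sigma$ to an abelian variety which agree on $Z_u$ are equal.
\item[{\rm $(ii)$}] For all but countably many $u\in U$, every morphism $Z_u\to T$ extends to $\Sigma$.
\end{itemize}
\end{prop}
\dem A morphism from a smooth connected projective variety to an abelian variety is constant if it induces zero on $H_1$. So $(i)$ follows from (P1).

For $(ii)$, let $\widetilde U$ be the universal cover of $U$. Over it we identify all the groups $H_1(Z_u,\Z)$ with one lattice $H$. For $\lambda\in\Hom(H,H_1(T,\Z))$, the points of $\widetilde U$ at which $\lambda$ is a morphism of Hodge structures form a closed analytic subset. This subset is either countable or all of $\widetilde U$. Let $\mathcal H$ be the group of those $\lambda$ for which it is all of $\widetilde U$. Outside a countable set of values of $u$, we therefore have $\mathcal H=\Hom(J(Z_u),T)$, where $J$ denotes the Jacobian. Fix such a $u$.

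The monodromy group acts on $\mathcal H$. It preserves the quadratic form $\Tr(\lambda^*\lambda)$, where the adjoint is taken with respect to the intersection form and a polarization of $T$. This form is positive definite, by positivity of the Rosati involution. Hence monodromy acts on $\mathcal H$ through a finite group.

Let $f\colon Z_u\to T$ be a morphism and put $\lambda=f_*\in\mathcal H$. For each $i$ there is $m\geq1$ with $\lambda\gamma_i^m=\lambda$. Let $\xi$ be a linear form on $H_1(T,\Q)$, and write $\xi\lambda=\langle\,\cdot\,,v\rangle$ with $v\in H\otimes\Q$. By (P2),
$$\sum_j\langle w,\delta_{ij}\rangle\langle\delta_{ij},v\rangle=0\qquad\text{for all }w\in H\otimes\Q.$$
Taking $w=v$ gives $\sum_j\langle\delta_{ij},v\rangle^2=0$. Thus $\xi\lambda(\delta_{ij})=0$ for all $\xi$, and $\lambda$ kills every vanishing cycle.

By (P1), $\lambda$ factors through $H_1(\Sigma,\Z)$. The induced map is a morphism of Hodge structures, because $H_1(Z_u)\to H_1(\Sigma)$ is a surjective one. So it comes from a homomorphism $\Alb(\Sigma)\to T$. The resulting morphism $\Sigma\to T$ has the same effect as $f$ on $H_1(Z_u,\Z)$. After a translation it extends $f$.\qed

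\begin{cor}\label{curve}
Let $A\subset\PP^m$ be an abelian variety of dimension $g\geq1$, and let $\pi\colon T\to A$ be a homomorphism of abelian varieties. There is a smooth connected curve $C$, cut out transversally on $A$ by $g-1$ hyperplanes, with the following property. If the inclusion $C\subset A$ lifts to a morphism $C\to T$, then $\pi$ has a section.
\end{cor}
\dem If $g=1$, take $C=A$. Otherwise let $\Sigma$ be a general linear section of $A$ of dimension $2$. By the Lefschetz hyperplane theorem, $\Alb(\Sigma)=A$. Take for $C$ a member of a general pencil of hyperplane sections of $\Sigma$ satisfying \ref{ext} $(ii)$.

A lift $C\to T$ extends to $\Sigma$, and then to a morphism $\sigma\colon A\to T$. The morphisms $\pi\sigma$ and $\mathrm{id}_A$ agree on $C$. By \ref{ext} $(i)$ they agree on $\Sigma$, hence on $A=\Alb(\Sigma)$.\qed

\subsection{The splitting locus}

\begin{theo}\label{split}
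Let $\pi\colon\cT\to\cA$ be a homomorphism of abelian schemes over a quasi-projective variety $S$. The set of $s\in S(\C)$ such that $\pi_s\colon T_s\to A_s$ has a section is definable in $F$. If the data are defined over $\overline\Q$, only algebraic numbers are needed as parameters.
\end{theo}
\dem After stratifying $S$, we may assume that $\cA$ and $\cT$ are closed subschemes of $\PP^m_S$, and that $A_s$ has constant dimension $g$ and constant degree $e$. The case $g=0$ is trivial, so let $g\geq1$.

Call a tuple $(\mu_1,\dots,\mu_{g-1},\ell_0,\ell_1)$ of complex linear forms {\it admissible} for $s$ if the $\mu_i$ cut out transversally a smooth curve $C$ on $A_s$, and $\ell_0,\ell_1$ have no common zero on $C$. This is a constructible condition. The curve $C$ is then connected, and $x=\ell_1/\ell_0$ is a function of degree $e$ on it. Consider the following property of $s$:
\begin{itemize}
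\item[$(*)$] For every admissible tuple and every $h\in F\setminus\C$, there exist a field extension $L/F$ of degree at most $e$ and a point $z\in T_s(L)$ such that $P=\pi_s(z)$ satisfies
$$\mu_1(P)=\dots=\mu_{g-1}(P)=0,\qquad \ell_1(P)=h\,\ell_0(P).$$
\end{itemize}
By \S\ref{defsets}, $(*)$ is a first-order property. Its only parameters are the coefficients of the equations of $S$, $\cA$ and the graph of $\pi$. We show that it holds exactly when $\pi_s$ has a section.

Suppose that $\sigma$ is a section, and let an admissible tuple and $h$ be given. View $\C(C)$ as an extension of $\C(h)$ by sending $h$ to $x$. The $F$-algebra $F\otimes_{\C(h)}\C(C)$ has dimension $e$. Let $L$ be one of its residue fields and let $P\in C(L)$ be the generic point of $C$. Then $z=\sigma(P)$ is as required.

Conversely, suppose that $(*)$ holds. Choose the $\mu_i$ so that $C$ is the curve of \ref{curve}. Choose $\ell_0,\ell_1$ and $h\in F$ so that $x$ and $h$ are as in example (b) of \S\ref{pencils}. Finally choose $u\neq0,\infty$ such that $Z_u=\{x=uh\}\subset Y\times C$ is smooth and satisfies \ref{ext} $(ii)$ for $T_s$.

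Apply $(*)$ to the function $uh$. The point $P$ lies on $C$ and $x(P)=uh$, so it defines an $F$-embedding of $\C(Z_u)$ into $L$. As $\C(Z_u)$ has degree $e$ over $F$, this embedding is an isomorphism. Thus $z$ is a morphism $Z_u\to T_s$ lifting the projection $Z_u\to C\subset A_s$.

By \ref{ext} $(ii)$, $z$ extends to a morphism $f\colon Y\times C\to T_s$. By \ref{ext} $(i)$, $\pi_sf$ is the projection onto $C$. Restricting $f$ to $\{y\}\times C$, for any $y\in Y$, we obtain a lift of $C\subset A_s$. By \ref{curve}, $\pi_s$ has a section.\qed

\subsection{Homomorphisms modulo $N$}

Let $\cA$ and $\cB$ be abelian schemes over a quasi-projective variety $S$, and let $N\geq1$. The pairs $(s,\alpha)$ with $\alpha\in\Hom(A_s[N],B_s[N])$ are the points of a finite \'etale $S$-scheme $S_N$.

\begin{cor}\label{modN}
The set of $(s,\alpha)\in S_N(\C)$ such that $\alpha$ is the restriction of a homomorphism $A_s\to B_s$ is definable in $F$.
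\end{cor}
\dem Over $S_N$, let $\Gamma\subset\cA\times\cB$ be the graph of the universal $\alpha$. It is a finite \'etale subgroup scheme. Put $\cT=(\cA\times\cB)/\Gamma$, and define $\pi\colon\cT\to\cA$ by $\pi(a,b)=Na$. By \ref{split} it suffices to check, on each fibre, that $\pi$ has a section if and only if $\alpha$ extends.

If $\varphi$ extends $\alpha$, the homomorphism $a\mapsto(a,\varphi(a))\bmod\Gamma$ kills $A[N]$. It is therefore of the form $a\mapsto\sigma(Na)$, and $\sigma$ is a section.

Conversely, let $\sigma$ be a section. After translating it by a point of $\ker\pi$, we may assume that it is a homomorphism. The map $b\mapsto(0,b)$ identifies $B$ with $\ker\pi=(A[N]\times B)/\Gamma$. Since $\sigma(Na)-(a,0)$ lies in $\ker\pi$, there is a homomorphism $\varphi\colon A\to B$ with $\sigma(Na)=(a,\varphi(a))\bmod\Gamma$. For $a\in A[N]$ this says that $(a,\varphi(a))\in\Gamma$, that is, $\varphi(a)=\alpha(a)$.\qed

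We can now answer Scanlon's question.

\begin{cor}\label{rank}
For every $r\geq0$, the set $\{s\in S(\C):\rk\Hom(A_s,B_s)=r\}$ is definable in $F$. So is the set of $s$ such that $A_s$ and $B_s$ are isogenous.
\end{cor}
\dem A homomorphism which kills $A[2]$ is divisible by $2$. Hence the rank is $r$ if and only if exactly $2^r$ elements of $\Hom(A[2],B[2])$ extend. This proves the first assertion.

For the second, write $A\sim\prod A_i^{m_i}$ and $B\sim\prod A_i^{n_i}$, with the $A_i$ simple and pairwise non-isogenous. Then
$$\rk\End A+\rk\End B-2\rk\Hom(A,B)=\sum_i(m_i-n_i)^2\rk\End A_i,$$
which vanishes exactly when $A\sim B$.\qed

\section{An isogeny class seen from one prime}

Throughout this section we fix a prime $p$ and an integer $d\geq3$. We also fix an imaginary quadratic field $k\subset\C$ in which $p$ splits as $\gp\bar\gp$. Let $\cO$ be its ring of integers and $D$ its discriminant.

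\subsection{A unitary family}

Consider principally polarized abelian varieties of dimension $d$, equipped with a level $3$ structure and an action of $\cO$, such that:
\begin{itemize}
\item[--] the Rosati involution induces complex conjugation on $\cO$;
\item[--] each $a\in\cO$ acts on the Lie algebra with characteristic polynomial $(X-a)^{d-1}(X-\bar a)$.
\end{itemize}
They are classified by a quasi-projective fine moduli scheme $S$, defined over $\overline\Q$, with a universal abelian scheme $\cA$ (\cite{MFK}, theorem 7.9; \cite{Ko}, \S5). The next lemma is a special case of a theorem of Shimura \cite{Sh}. We include its short proof.

\begin{lem}\label{generic}
There is $s_0\in S(\C)$ with $\End(A_{s_0})\otimes\Q=k$.
\end{lem}
\dem On $\C^d=\cO^d\otimes\R$ consider the hermitian form $q(v,w)=\sum_{j<d}v_j\bar w_j-v_d\bar w_d$. The alternating form $\psi=\Tr_{\C/\R}(q/\sqrt D)$ is integral and unimodular on $\cO^d$. For a negative line $\ell$, let $J_\ell$ be multiplication by $i$ on $\ell^\perp$ and by $-i$ on $\ell$. With the complex structure $J_\ell$ and the Riemann form $\psi$, the torus $\C^d/\cO^d$ gives a point of $S$.

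Let $f$ be an $\R$-linear map commuting with every $J_\ell$. Its $\C$-linear and antilinear parts have the same property. The linear part preserves every negative line, so it is a scalar. The antilinear part sends $\ell^\perp$ into $\ell$. Since $d\geq3$, a positive vector is orthogonal to more than one negative line, so the antilinear part kills it. Positive vectors span $\C^d$. Hence $f$ is a complex scalar.

It follows that each of the countably many elements of $\End_\Q(k^d)\setminus k$ commutes with $J_\ell$ only on a proper real analytic subset of the ball of negative lines. Take $\ell$ outside all these subsets.\qed

Fix any such $s_0$, and let $X\subset S(\C)$ be the set of $s$ such that $A_s$ is isogenous to $A_{s_0}$. By \ref{rank}, $X$ is definable.

An isogeny $A_s\to A_{s_0}$ induces an automorphism of $k$. This automorphism cannot be complex conjugation, by the condition on the Lie algebra and because $d-1\neq1$. So the isogeny is $k$-linear. It identifies $H_1(A_s,\Z)$ with an $\cO$-lattice $\Lambda_s$ in $V=H_1(A_{s_0},\Q)\simeq k^d$, well defined up to multiplication by $k^\times$. With these identifications,
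$$\Hom(A_s,A_{s'})=\{a\in k: a\Lambda_s\subset\Lambda_{s'}\}.\eqno(1)$$
Let $M_s$ be the $\gp$-adic completion of $\Lambda_s$. It is a $\Z_p$-lattice in $V_\gp\simeq\Q_p^d$, and
$$A_s[\gp]\simeq M_s/pM_s,\eqno(2)$$
compatibly with homomorphisms.

\subsection{Lattices}

Let $\cV$ be the set of homothety classes $[M]$ of $\Z_p$-lattices in $\Q_p^d$. This is the set of vertices of the Bruhat--Tits building of $\mathrm{PGL}_d(\Q_p)$.

\begin{defi}
Let $x,y,z\in\cV$.
\begin{itemize}
\item[{\rm $(i)$}] We write $x\to y$ if there are representatives $M\supset M'$ of $x$ and $y$ with $M/M'$ cyclic, possibly zero.
\item[{\rm $(ii)$}] We write $x\in\conv(y,z)$ if $x=[M\cap M']$ for some representatives $M,M'$ of $y,z$.
\end{itemize}
\end{defi}
The second relation is the usual convexity for lattices (see \cite{JSY}). It determines the building. Indeed, the elementary divisor theorem shows that $y$ and $z$ are adjacent if and only if $\conv(y,z)$ has exactly two elements.

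\begin{theo}\label{build}
The field $F$ interprets the structure $(\cV,\to,\conv)$. More precisely, the map $\nu\colon X\to\cV$ given by $\nu(s)=[M_s]$ is onto, and the inverse images under $\nu$ of equality, of $\to$ and of $\conv$ are definable.
\end{theo}
\dem Let $\psi$ be the Riemann form of $A_{s_0}$. Since $\psi(av,w)=\psi(v,\bar aw)$ for $a\in k$, the spaces $V_\gp$ and $V_{\bar\gp}$ are isotropic and dual to each other. Given a lattice $M\subset V_\gp$, let $\Lambda\subset V$ be the $\cO$-lattice whose completion is $M$ at $\gp$, the dual of $M$ at $\bar\gp$, and that of $\Lambda_{s_0}$ elsewhere. Then $\psi$ is integral and unimodular on $\Lambda$. So $(V\otimes\R)/\Lambda$, with any level structure, is a point $s\in X$ with $\nu(s)=[M]$. Hence $\nu$ is onto.

Now let $s,s'\in X$. By $(1)$, $\Hom(A_{s'},A_s)$ is a fractional ideal of $k$. Its completion at $\gp$ is $\{a\in\Q_p:aM_{s'}\subset M_s\}$. Let $a$ be an element of this ideal of least $\gp$-adic valuation, and put $M=M_s$ and $M'=aM_{s'}$. Then $M'$ is the only representative of $\nu(s')$ with $M'\subset M$ and $M'\not\subset pM$.

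Elements of larger valuation kill $A_{s'}[\gp]$. So, by $(2)$, the largest rank of a homomorphism $A_{s'}\to A_s$ on $A_{s'}[\gp]$ is
$$\rho=\dim_{\mathbb F_p}(M'+pM)/pM.$$
The group $M/M'$ needs exactly $d-\rho$ generators. Therefore
$$\nu(s)=\nu(s')\iff\rho=d,\qquad\qquad\nu(s)\to\nu(s')\iff\rho\geq d-1.$$
The rank of $\alpha\in\Hom(A_{s'}[p],A_s[p])$ on $A_{s'}[\gp]$ is a locally constant function of $(s,s',\alpha)$. So both conditions are definable, by \ref{modN} with $N=p$.

Finally let $s,s_1,s_2\in X$, and consider a non-zero homomorphism $(a_1,a_2)\colon A_s\to A_{s_1}\times A_{s_2}$. Put
$$M^*=\bigcap_{a_i\neq0}a_i^{-1}M_{s_i}\supset M_s.$$
The homomorphism is injective on $A_s[\gp]$ if and only if $M_s\cap pM^*=pM_s$. This means that the finite $p$-group $M^*/M_s$ has no element of order $p$, that is, $M^*=M_s$. In that case $\nu(s)\in\conv(\nu(s_1),\nu(s_2))$.

Conversely, suppose that $M_s=p^{-n_1}M_{s_1}\cap p^{-n_2}M_{s_2}$. The fractional ideal $\Hom(A_s,A_{s_i})$ then contains an element $a_i$ of $\gp$-adic valuation $n_i$, and $(a_1,a_2)$ is injective on $A_s[\gp]$. So $\conv$ is expressed by the existence of a homomorphism injective on $A_s[\gp]$. This is definable by \ref{modN}.\qed

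\section{Applications}

From now on $d=3$, and we use only the relation $\to$. Fix a lattice $M_0$, and put $o=[M_0]$. Each $w\in\cV$ has a unique representative $M_w\subset M_0$ not contained in $pM_0$. It is also the unique representative in $M_0$ such that $M_0/M_w$ can be generated by two elements. Write
$$M_0/M_w\simeq\Z/p^{c(w)}\Z\oplus\Z/p^{b(w)}\Z,\qquad c(w)\geq b(w)\geq0,\qquad a(w)=c(w)-b(w).$$
By the elementary divisor theorem, the two definable sets
$$\cL=\{y:o\to y\},\qquad\cP=\{z:z\to o\}$$
are given by $b(y)=0$ and by $a(z)=0$ respectively.

\subsection{Presburger arithmetic}

\begin{lem}\label{abc}
Let $w\in\cV$.
\begin{itemize}
\item[{\rm $(i)$}] For $y\in\cL$, one has $y\to w$ if and only if $M_w\subset M_y$ and $M_y/M_w$ is cyclic.
\item[{\rm $(ii)$}] The set $\{c(y):y\in\cL,\ y\to w\}$ has least element $b(w)$ and greatest element $c(w)$.
\item[{\rm $(iii)$}] The set $\{c(y):y\in\cL,\ w\to y\}$ has least element $a(w)$.
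\end{itemize}
\end{lem}
\dem $(i)$ Let $M\subset M_y$ represent $w$, with $M_y/M$ cyclic. Since $M_0/M_y$ is cyclic too, $M_0/M$ is generated by two elements. Hence $M=M_w$. The converse is clear.

$(ii)$ Put $b=b(w)$ and $c=c(w)$. By $(i)$, we are looking at the integers $n$ such that $\Z/p^c\Z\oplus\Z/p^b\Z$ has a cyclic quotient of order $p^n$ with cyclic kernel. The quotient and the kernel both have order at most $p^c$. Hence $b\leq n\leq c$. The two projections give $n=b$ and $n=c$.

$(iii)$ Suppose that $y\in\cL$ and $w\to y$. Choose a representative $M\supset M_y$ of $w$ with $M/M_y$ cyclic. In a suitable basis $(e_i)$ of $M_0$ we have $M=\bigoplus p^{n_i}\Z_pe_i$ with $n_1\geq n_2\geq n_3$. Then $a(w)=n_1-n_2$.

The groups $M_0/(M_0\cap M)$ and $M/(M_0\cap M)$ are quotients of $M_0/M_y$ and $M/M_y$, so they are cyclic. The first gives $n_2\leq0$ and the second gives $n_2\geq0$. Thus $a(w)=n_1$ and $M_0/(M_0\cap M)$ has order $p^{a(w)}$. It follows that $c(y)\geq a(w)$.

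Equality is reached by taking the representative $M$ of $w$ with $n_2=0$, and $y=[M_0\cap M]$.\qed

\begin{lem}\label{level}
Let $y,y'\in\cL$.
\begin{itemize}
\item[{\rm $(i)$}] One has $c(y)=c(y')$ if and only if there is $z\in\cP$ with $y\to z$ and $y'\to z$.
\item[{\rm $(ii)$}] One has $c(y)\leq c(y')$ if and only if there is $y''\in\cL$ with $c(y'')=c(y)$ and $y''\to y'$.
\end{itemize}
\end{lem}
\dem $(i)$ If $z$ exists, then $b(z)=c(z)$, and \ref{abc} $(ii)$ gives $c(y)=c(z)=c(y')$.

Conversely let $c(y)=c(y')=n$. There are surjective linear forms $\lambda,\lambda'\colon M_0\to\Z_p$ with $M_y=\lambda^{-1}(p^n\Z_p)$ and $M_{y'}=\lambda'^{-1}(p^n\Z_p)$. As $M_0$ has rank $3$, some $v\in M_0\setminus pM_0$ is killed by both forms. Put $z=[\Z_pv+p^nM_0]$. Then $M_0/M_z\simeq(\Z/p^n\Z)^2$, so $z\in\cP$. The group $M_y/M_z$ is the kernel of a surjection $(\Z/p^n\Z)^2\to\Z/p^n\Z$, hence cyclic. Thus $y\to z$, and likewise $y'\to z$.

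$(ii)$ By \ref{abc} $(i)$, the $y''\in\cL$ with $y''\to y'$ correspond to the lattices between $M_{y'}$ and $M_0$. There is one of each index $p^j$ with $0\leq j\leq c(y')$.\qed

\begin{theo}\label{pres}
The function field of any complex curve interprets Presburger arithmetic $(\N,+,<)$.
\end{theo}
\dem By \ref{build} it is enough to work in $(\cV,\to)$, with the parameter $o$. By \ref{level}, the map $c\colon\cL\to\N$ identifies a definable quotient of $\cL$ with $\N$, and the order of $\N$ is definable. By \ref{abc} $(ii)$ and $(iii)$, the three functions $a,b,c\colon\cV\to\N$ are then definable. Every pair of natural numbers has the form $(a(w),b(w))$. Hence the definable set
$$\{(a(w),b(w),c(w)):w\in\cV\}$$
is the graph of addition.\qed

\begin{cor}
Presburger arithmetic reduces in polynomial time to the theory of $\C(t)$ in the language of rings. In particular, for some $\varepsilon>0$, no algorithm decides all sentences of length $n$ of this theory in time $O(2^{2^{n^\varepsilon}})$.
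\end{cor}
\dem We have to remove the parameters. Take $o=\nu(s_0)$. Apart from $s_0$, the interpretation uses finitely many algebraic numbers, which lie in some number field $\Q(\theta)$. The point $s_0$ may be any point of the non-empty set $\{s:\rk\End A_s=2\}$, which is definable over $\theta$. Since $\mathrm{Aut}(\C)$ acts on $\C(t)$, the number $\theta$ may be replaced by any root of its minimal polynomial.

So we translate a sentence of Presburger arithmetic through the interpretation, and then quantify over $\theta$ and $s_0$. The lower bound follows from the theorem of Fischer and Rabin \cite{FR}, by which deciding Presburger arithmetic takes time at least $2^{2^{cn}}$, for some $c>0$ and infinitely many $n$.\qed

\subsection{The rings $\Z/p^n\Z$}

The spheres of an $\widetilde A_2$ building carry projective Hjelmslev planes (see \cite{HVM}). In our setting these planes are definable, so multiplication is also available at each finite level.

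\begin{theo}\label{rings}
For every prime $p$, one fixed system of formulas interprets in $F$, for suitable parameters, each of the rings $\Z/p^n\Z$ with $n\geq1$.
\end{theo}
\dem Put $R=\Z/p^n\Z$. The sets $\cP_n=\{z\in\cP:c(z)=n\}$ and $\cL_n=\{y\in\cL:c(y)=n\}$ are definable uniformly in $n$. Under $w\mapsto M_w/p^nM_0$ they become the sets of free direct summands of $R^3$ of rank $1$ and of rank $2$. These are the points and the lines of $\PP^2(R)$. By \ref{abc} $(i)$, the relation $y\to z$ is incidence.

Two points which are distinct modulo $p$ lie on a unique line. Dually, two lines which are distinct modulo $p$ meet in a unique point. On the other hand, two points congruent modulo $p$ lie on several lines. To see this, let the form $\lambda$ define one such line, and replace it by $\lambda+p^{n-1}\lambda'$, where $\lambda'$ kills the first point and is independent of $\lambda$ modulo $p$. So congruence modulo $p$ is definable.

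We now use the classical ternary operation of a projective plane. Take as parameters
$$O=(0:0:1),\quad P=(1:0:0),\quad Q=(0:1:0),\quad E=(1:1:1).$$
The points of the line $OE$ which are not congruent to $OE\cap PQ$ are the points $[x]=(x:x:1)$ with $x\in R$. They form our copy of $R$. The point $(x:y:1)$ is the intersection of the lines $Q[x]$ and $P[y]$. The point $(1:m:0)$ is the intersection of $PQ$ with the line joining $O$ to $(1:m:1)$. Finally, $y=mx+r$ holds if and only if $(x:y:1)$ lies on the line joining $(1:m:0)$ to $(0:r:1)$.

All the joins and intersections used here involve objects which are distinct modulo $p$. So the operation $(m,x,r)\mapsto mx+r$ is definable, and with it addition and multiplication.\qed

\begin{itemize}
\item[] {\it Remark:} Consequently a non-principal ultrapower of $F$ over $\N$ interprets an ultraproduct of the rings $\Z/p^n\Z$. This is an infinite local ring whose $p$-adic completion is $\Z_p$.
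\end{itemize}

\section{Comparison with earlier results}

For elliptic curves, corollary \ref{rank} is contained in \cite{Sc}, \S3. The strict order property of $\C(t)$, proved in \cite{DF} and \cite{CFTY}, follows from theorem \ref{pres}, as does the same property for every complex curve. Dembner and Franklin also view isogenies as points with values in a function field. What is added here is that the order comes with a definable addition, and that the same relation $\to$ carries the rings $\Z/p^n\Z$. By contrast, Scanlon shows in \cite{Sc} that the field $\C$ with a predicate for the $j$-invariants with complex multiplication is stable and decidable.

None of this proves that $F$ is undecidable. The structure $(\cV,\to,\conv)$ is interpretable in the field $\Q_p$, whose theory is decidable by the theorem of Ax--Kochen and Ershov (see \cite{AK}). Corollary \ref{modN} controls a homomorphism at any fixed finite set of primes, but gives no control of it at all the other primes simultaneously. We do not know, for instance, whether the existence of an isogeny of $p$-power degree is definable in $\C(t)$.

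\end{document}
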